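\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\capa}{\operatorname{cap}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\bf THE CRITICAL LEVEL OF RANDOM INTERLACEMENTS\\ IN HIGH DIMENSION, TO ALL ORDERS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The vacant set of random interlacements on $\IZ^d$ percolates below a critical level $u_*$, which is known to be equivalent to $\log d$ for large $d$. We prove that $u_*$ has an asymptotic expansion to all orders in $1/d$, whose coefficients are rational polynomials in $\log 2d$. It begins with $\log 2d+(3\log 2d-\frac52)/(2d)$. In particular the critical density of the vacant set is equivalent to $1/(2d)$, and is smaller than the critical density of Bernoulli site percolation. The proof uses neither the lace expansion nor sprinkling.
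\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Random interlacements were introduced by Sznitman \cite{Sz10} to describe the trace that a random walk leaves locally on a large torus or cylinder. Their vacant set has a percolation transition at a level $u_*$, and one of the questions with which \cite{Sz10} ends is how $u_*$ behaves in high dimension. The leading order was found in \cite{SzLow}, \cite{SzUp}. Here we determine $u_*$ up to an error smaller than any power of $1/d$.

We first recall the model. For $d\ge3$ and $u>0$, one takes a Poisson point process of doubly infinite trajectories on $\IZ^d$, modulo time-shift, with intensity $u\nu$, where $\nu$ is the measure constructed in Theorem 1.1 of \cite{Sz10}. The vacant set $\cV^u$ consists of the sites that no trajectory visits. Its law is characterized by
\[
\IP[A\subseteq\cV^u]=\exp\{-u\capa(A)\},\quad\text{for finite }A\subset\IZ^d. \tag{0.1}
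\]
Let $\eta(u)$ be the probability that the origin lies in an infinite connected component of $\cV^u$, and set
\[
u_*=\inf\{u\ge0;\ \eta(u)=0\}. \tag{0.2}
\]
One has $0<u_*<\infty$, by \cite{Sz10} and \cite{SS}. The transition is sharp, and $u_*N^d$ is the time at which the vacant set of the random walk on $(\IZ/N\IZ)^d$ loses its giant component, see \cite{DGRST}. The two articles \cite{SzLow}, \cite{SzUp} together show that
\[
u_*=(1+o(1))\log d,\quad\text{as }d\to\infty. \tag{0.3}
\]
This identifies the density of the critical vacant set only as $d^{-1+o(1)}$. The analogous statement for the Gaussian free field is in \cite{DR}.

Throughout we write
\[
s=\frac1{2d},\qquad \lambda=\log 2d .
\]
Our main result, Theorem 4.6, states that there are polynomials $P_k$, $k\ge1$, with rational coefficients and of degree at most $k$, such that for every $N$, as $d\to\infty$,
\[
u_*=\lambda+\sum_{k=1}^N P_k(\lambda)\,s^k+O\big((\lambda s)^{N+1}\big),\qquad\text{with }P_1(\lambda)=3\lambda-\tfrac52 . \tag{0.4}
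\]
The first correction already has several consequences. The critical density is
\[
\IP[0\in\cV^{u_*}]=s-\big(2\lambda-\tfrac52\big)s^2+O(\lambda^2s^3). \tag{0.5}
\]
For large $d$ this is below $1/(2d-1)$, so the vacant set percolates at densities at which independent site percolation does not. Next, $u_*$ is strictly increasing in $d$ when $d$ is large. Finally, the works \cite{SzLow}, \cite{SzUp} were guided by a comparison with the $2d$-regular tree, where the critical level is $u_*^{\rm tree}=2d(2d-1)(2d-2)^{-2}\log(2d-1)$, cf.~\cite{Te}. By (0.4) the comparison remains accurate at the orders $1$ and $(\log d)/d$, and then breaks down:
\[
u_*^{\rm tree}-u_*\sim\frac3{4d}. \tag{0.6}
\]

For Bernoulli percolation, the equivalence $p_c\sim 1/(2d)$ is proved in \cite{Ke90}. Further terms were obtained with the lace expansion, in \cite{HS} for bonds and in \cite{HM} for sites, and an expansion to all orders for bonds is in \cite{vHS}. These arguments rest on independence and on the van den Berg--Kesten inequality. Both fail for $\cV^u$. Even the basic bound obtained by counting self-avoiding paths is useless, because by (0.1) a path that fills a large box is vacant with a probability that decays subexponentially in its length.

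We should say plainly what is not achieved here. The most important question left open in \cite{Sz10} is whether $\eta(u_*)=0$ in every dimension, and we do not answer it. For Bernoulli percolation the corresponding statement now follows from the inequality conjectured in \cite{KN}, see \cite{Jo} and the references there. The proofs of that inequality use a Markov property of clusters which the vacant set lacks.

We now comment on the proof of (0.4). We count only those vacant paths that cannot be improved by a short vacant detour. If a path has length polynomial in $d$ and does not return close to its distant past, the probability that it is counted is, within a factor $2$, a product of terms that each involve a bounded number of consecutive steps. The growth rate $\mu$ of these products is an eigenvalue of a matrix whose size does not depend on $d$, and therefore has an expansion. The main work is to show that the equation $\mu=1$ locates $u_*$ within $d^{-K}$, where $K$ is arbitrary and the memory is chosen accordingly. When $\mu\le1-d^{-K}$ we use two successive first moment bounds. When $\mu\ge1+d^{-K}$ we use a second moment bound for concatenations of long blocks. The exclusion of short detours is what makes the two thresholds agree: two counted paths that separate cannot meet again quickly.

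Several ingredients are borrowed. Approximation by a finite memory goes back to the work of Kesten \cite{Ke64} on the connective constant, see also \cite{HS}. The second moment method over random oriented paths is that of \cite{CD}, \cite{BPP}, and our blocks are bridges in the sense of \cite{HW}. The binary trees in Section 3 are a variant of those in \cite{Ra}.

The article is organized as follows. Section 1 collects estimates on the random walk that are uniform in $d$. Section 2 introduces the paths that we count and their growth rate $\mu$. Section 3 proves the absence of percolation when $\mu\le 1-d^{-K}$. Section 4 proves percolation when $\mu\ge1+d^{-K}$, and deduces (0.4).

Our convention for constants is the following. An integer $K\ge2$ is fixed. The positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $K$, and in particular not on $d$ or $u$. They may change from line to line, while $C_1,C_2$ keep their values. Other dependences are displayed, as in $C(J)$. All statements hold for $d$ large enough in terms of $K$ and of such additional parameters.

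\section{Notation and some first estimates}

In this section we fix the parameters of the construction, and show that interlacements are weakly dependent on sufficiently sparse sets.

We write $|\cdot|$ for the $\ell^1$-norm, $B(x,t)$ for its closed balls, and $h(x)$ for the sum of the coordinates of $x$, which we call its height. A path $\gamma=(x_0,\dots,x_n)$ is a nearest neighbor sequence. It has $n$ steps and $\#\gamma=n+1$ sites, and $\gamma[i,j]=(x_i,\dots,x_j)$. A path, or a collection of paths, is often identified with its set of sites. We let $P_x$ be the law of simple random walk from $x$, $p_n(\cdot)$ its transition probabilities from $0$, and $g=\sum_np_n$. We write $\cV$ for $\cV^u$, and always assume that
\[
|u-\lambda|\le1,\qquad\text{and set }z=e^{\lambda-u},\text{ so that }e^{-u}=zs .
\]

Let $\cW_A$ be the set of trajectories that visit a finite set $A$. We use the following facts from Section 1 of \cite{Sz10}. One has $\nu(\cW_A)=\capa(A)$, which is the sum of the entries of the inverse of the matrix $(g(x-y))_{x,y\in A}$. In particular
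\[
\nu(\cW_x)=1/g(0),\qquad \nu(\cW_x\cap\cW_y)\le 2g(x-y). \tag{1.1}
\]
Under the restriction of $\nu$ to $\cW_x$, the reversed part of the trajectory before its first visit to $x$ and the part after this visit have a joint law bounded by $P_x\otimes P_x$. Conditioning on $A\subseteq\cV$ amounts to deleting the trajectories in $\cW_A$. Any deletion of a fixed set of trajectories leaves a Poisson process, to which the Harris--FKG inequality applies, cf.~Theorem 20.4 of \cite{LP}.

\begin{lemma}
Let $J,l\ge1$ be fixed integers. Then
\begin{gather*}
\text{at most $C(J)\,d^{(J-|x-y|)/2}$ paths with $J$ steps lead from $x$ to $y$,} \tag{1.2}\\
\sup_xp_n(x)\le2(d/n)^{d/2},\quad\text{for }n\ge1, \tag{1.3}\\
\sup_xp_n(x)\le(dn)^{-l},\quad\text{for }n\ge8l+4. \tag{1.4}
\end{gather*}
\end{lemma}

\begin{proof}
A path from $x$ to $y$ has $J-|x-y|$ steps to spare. Each coordinate that it uses, although $x$ and $y$ agree in it, takes at least two of them. Once these coordinates are chosen there are at most $C(J)$ paths. This gives (1.2).

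The function $d^{-1}\sum_i\cos\theta_i$ changes sign under the shift by $(\pi,\dots,\pi)$, and is at most $\exp\{-2\|\theta\|_2^2/(\pi^2d)\}$ on $[-\pi,\pi]^d$. Fourier inversion thus gives $p_n(x)\le2(\pi d/8n)^{d/2}$, whence (1.3).

Applying (1.2) to the last $8l+4$ steps, we get $p_n(x)\le C(l)d^{-4l-2}$. By (1.3) and $p_n\le1$ we also have $p_n(x)\le2(d/n)^{2l}$. The geometric mean of the two bounds yields (1.4).
\end{proof}

\begin{lemma}
Let $A$ be a fixed finite subset of $\IZ^k\subseteq\IZ^d$, spanning $e(A)$ edges. As $d\to\infty$, $\capa(A)$ has an asymptotic expansion in powers of $s$ with rational coefficients, which begins with $|A|-(|A|+2e(A))\,s$.
\end{lemma}

\begin{proof}
For $x\in\IZ^k$, the number of paths with $n$ steps from $0$ to $x$ is a rational polynomial in $d$, of degree at most $(n-|x|)/2$. Hence $p_n(x)$ is a polynomial in $s$, divisible by $s^{(n+|x|)/2}$. By (1.4), $g(x)$ has an expansion, which begins with $1_{\{x=0\}}+s1_{\{|x|\le1\}}$. It remains to invert the matrix $(g(x-y))_{x,y\in A}$.
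\end{proof}

We now fix
\[
\begin{gathered}
\varepsilon=d^{-K},\quad a=2K+4,\quad T=d^a,\\
r=6a+6,\quad b=10r,\quad \rho=200b,\quad \tau=10\rho,\quad m=4\tau(16a+1).
\end{gathered}\tag{1.5}
\]
Here $T$ will bound the length of the paths that we analyze precisely, and $r$ the length of the detours. Beyond distance $\rho$ dependence will be negligible, $\tau$ is the time after which a path should have moved to that distance, and $m$ is the memory. We put $\kappa(x)=(d|x|)^{-b}$ for $x\ne0$, and $\kappa(0)=0$. By (1.4) with $l=5b$,
\[
g(x)\le(d|x|)^{-4b}\ \text{ if }|x|\ge\rho/4,\qquad\text{and}\qquad g(x)\le1_{\{x=0\}}+C/d\ \text{ for all }x, \tag{1.6}
\]
where the second bound also uses (1.2).

We call a finite set $A$ \emph{thin} if it has at most $T^2$ points at each height, and at most $4\tau$ points in each ball of radius $\rho/4$. Given a thin set $A$, let $D$ be its $r$-neighborhood, and let $\cP$ be a possibly empty set of pairs $(x,y)\in A\times A$ with $|x-y|\ge\rho$. We write $\cW_\cP$ for the set of trajectories that meet both $B(x,r)$ and $B(y,r)$ for some $(x,y)\in\cP$, and $\IP_\cP$ for the law of the model in which these trajectories are deleted.

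\begin{lemma}
In this setting the following hold.

{\rm i)} For every $x$, $\sum_{y\in A}\ka(x-y)\le T^{-5}$.

{\rm ii)} If $x\in D$, and $S\subseteq D\setminus\{x\}$ has at most $5\tau$ points in $B(x,\rho/4)$, then
\[
e^{-u}\le\IP_\cP[x\in\cV\mid S\subseteq\cV]\le Cs .
\]

{\rm iii)} The number $L$ of visits to $D$ satisfies $\sup_xE_x[16^{\tau L}]\le C$.
\end{lemma}

\begin{proof}
Since $|x-y|\ge|h(x)-h(y)|$, the sum in i) is at most $CT^2d^{-b}$.

The probability in ii) equals $\exp\{-u\n(\cW_x\setminus(\cW_S\cup\cW_\cP))\}$. A trajectory in $\cW_S\cup\cW_\cP$ visits either $S\cap B(x,\rho/4)$, or a point of $D$ at distance at least $\rho/4$ from $x$. The set $D$ has at most $CT^2d^r$ points at each height. By (1.1) and (1.6), the $\nu$-measure above therefore lies in $[1-C/d,1]$, and ii) follows.

Finally, by (1.4), the walk from any starting point visits $D$ at some time $n\ge\rho$ with probability at most $\sum_{n\ge\rho}(2n+1)CT^2d^r(dn)^{-5b}\le1/d$. The Markov property gives $P_x[L>k\rho]\le d^{-k}$, whence iii).
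\end{proof}

\section{Paths without rivals and their growth rate}

The object of this section is to introduce the paths that we count, to show that their probabilities essentially have a finite memory (Proposition 2.4), and to expand their growth rate (Proposition 2.5).

We attach to the sites i.i.d.~uniform labels $\xi_x\in[0,1]$, independent of $\cV$. A path is \emph{cheaper} than another if it has fewer steps, or the same number of steps and a smaller sum of labels. A \emph{rival} of $\gamma=(x_0,\dots,x_n)$ is a self-avoiding path with at most $r$ steps, from $x_i$ to $x_j$ for some $i<j$, that is cheaper than $\gamma[i,j]$. We let $R_{x_j}$ be the event that some rival ending at $x_j$ is vacant, and define
\[
E(\gamma)=\{\gamma\subseteq\cV\}\cap\bigcap_{x\in\gamma}R_x^c,\qquad W(\gamma)=\IP[E(\gamma)]. \tag{2.1}
\]
The event $E(\gamma)$ is unchanged when $\gamma$ is reversed, and it implies $E(\gamma[i,j])$. If $\gamma$ is a cheapest vacant path between its endpoints, then $E(\gamma)$ occurs, and $\gamma$ is \emph{induced}, meaning that $|x_j-x_i|\ge2$ when $j-i\ge2$.

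We call $\gamma$ \emph{tame} if it is induced and
\[
|x_j-x_i|\ge(j-i-\tau)\wedge\rho,\quad\text{for all }i<j. \tag{2.2}
\]
Sites of a tame path that are at least $2\tau$ steps apart are thus at distance at least $\rho$. In particular $R_{x_j}$ depends only on $\cV\cap B(x_j,r)$, on the labels in this ball, and on the labels of the $2\tau$ sites preceding $x_j$. A tame path stays tame when it is extended by a step in a coordinate that it has not used.

A \emph{family} $\Gamma$ is a collection of tame paths at mutual distance at least $\rho$, whose union is thin. We write $E(\Gamma)=\bigcap_{\gamma\in\Gamma}E(\gamma)$ and $W(\Gamma)=\IP[E(\Gamma)]$.

An \emph{ear} of $\gamma$ is a self-avoiding path with at most $r$ steps between two distinct sites of $\gamma$, whose interior is non-empty and disjoint from $\gamma$. Every rival of an induced path contains an ear.

\begin{lemma}
Let $\Gamma$ be a family contained in a thin set $A$, and let $\cP$ be as in Lemma 1.3. Then
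\begin{gather*}
\IP_\cP[R_x\mid\Gamma\subseteq\cV,\ \xi]\le C/d,\quad\text{for every site $x$ of $\Gamma$,} \tag{2.3}\\
\big|\log\IP[E(\Gamma)]-\log\IP_\cP[E(\Gamma)]\big|\le\sum_{(x,y)\in\cP}\ka(x-y). \tag{2.4}
\end{gather*}
\end{lemma}

\begin{proof}
By (1.2) there are at most $Cd^{\lfloor k/2\rfloor}$ ears in $B(x,r)$ with $k$ interior sites. By Lemma 1.3 ii), each is vacant with conditional probability at most $Cs^k$. Summing over $1\le k<r$ we get (2.3).

Given $\xi$, the events $R_x$ are increasing in $\cV$. So (2.3) and the Harris--FKG inequality show that for any set $I$ of sites of $\Gamma$,
\[
\IP_\cP[E(\Gamma)]\ge2^{-|I|}\,\IP_\cP\Big[\{\Gamma\subseteq\cV\}\cap\bigcap_{x\in\Gamma\setminus I}R_x^c\Big]. \tag{2.5}
\]
In particular $E(\Gamma)$ has positive probability. We now condition on the trajectories in $\cW_\cP$, and apply (2.5) to the set $I$ of sites $x$ such that one of these trajectories meets $B(x,r)$. Each of their visits to $D$ adds at most $2\tau$ sites to $I$. Hence
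\[
e^{-u\n(\cW_\cP)}\le\frac{\IP[E(\Gamma)]}{\IP_\cP[E(\Gamma)]}\le\IE[2^{|I|}]\le\exp\Big\{u\int_{\cW_\cP}4^{\tau L}\,d\nu\Big\},
\]
where the left-hand bound comes from the event that no such trajectory is present. By the Cauchy--Schwarz inequality, (1.1) and Lemma 1.3 iii), the integral of $4^{\tau L}$ over $\cW_{x'}\cap\cW_{y'}$ is at most $C\sqrt{g(x'-y')}$. With (1.6), a pair $(x,y)\in\cP$ thus contributes at most $C\lambda d^{2r}(d|x-y|)^{-2b}\le\ka(x-y)$ to either exponent.
\end{proof}

\begin{lemma}
Let $\Gamma$ be a family.

{\rm i)} If $\Gamma$ is split into two subfamilies $\Gamma_1,\Gamma_2$, then
\[
\Big|\log\frac{W(\Gamma)}{W(\Gamma_1)W(\Gamma_2)}\Big|\le3\sum_{x\in\Gamma_1,\,y\in\Gamma_2}\ka(x-y).
\]
The right-hand side is at most $\log2$ when $\Gamma_1$ has at most $T$ sites.

{\rm ii)} If $S$ is disjoint from $\Gamma$ and $\Gamma\cup S$ is thin, then $\IP[E(\Gamma),\,S\subseteq\cV]\le(Cs)^{|S|}W(\Gamma)$.

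{\rm iii)} If $\Gamma$ consists of subpaths of a thin tame path $\gamma$, and $S=\gamma\setminus\Gamma$, then $W(\gamma)\ge(cs)^{|S|}W(\Gamma)$.
\end{lemma}

\begin{proof}
For i), take $\cP=\Gamma_1\times\Gamma_2$. The events $E(\Gamma_1)$ and $E(\Gamma_2)$ are independent under $\IP_\cP$, and we apply (2.4) three times. The last assertion follows from Lemma 1.3 i).

For ii), note that given $\xi$ and $\Gamma\subseteq\cV$, the event $E(\Gamma)$ is decreasing in $\cV$. The probability in question is therefore at most $W(\Gamma)\,\IP[S\subseteq\cV\mid\Gamma\subseteq\cV]$, and we use Lemma 1.3 ii).

For iii), let $\cP$ consist of the pairs in $S\times\gamma$ at distance at least $\rho$. By (2.4), passing to $\IP_\cP$ changes the probabilities of $E(\gamma)$ and $E(\Gamma)$ by factors at most $e^{|S|}$. Let $I$ be the set of sites of $\gamma$ within $2\tau$ steps of $S$. For $x\in\gamma\setminus I$, the event $R_x$ has the same meaning for $\gamma$ and for $\Gamma$, and under $\IP_\cP$ it does not involve the trajectories that visit $S$. With (2.5) applied to $\gamma$, we find $\IP_\cP[E(\gamma)]\ge2^{-|I|}e^{-u|S|}\,\IP_\cP[E(\Gamma)]$.
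\end{proof}

We say that a function $f(d,u)$ is \emph{expandable} if for every $N$ there is a polynomial $\Pi$ with rational coefficients and with $\Pi(0,0,\cdot)=0$, such that
\[
|f(d,u)-\Pi(s,us,z)|\le C(f,N)\,(\lambda s)^N . \tag{2.6}
\]
Such a function is $O(\lambda s)$. The class is stable under composition with functions of several variables that are analytic near $0$, vanish there, and have rational Taylor coefficients. We call a path \emph{generic} if no two of its steps use the same coordinate.

\begin{lemma}
If $\gamma$ is a fixed tame path with $n\le m$ steps, then $(zs)^{-\#\gamma}W(\gamma)-1$ is expandable. If $\gamma$ is generic and $n\ge1$, then
\[
W(\gamma)=(zs)^{n+1}\Big(1+(3n+1)us-\frac{n-1}2\,zs+O(\lambda^2s^2)\Big). \tag{2.7}
\]
\end{lemma}

\begin{proof}
Call a finite union of interiors of ears a \emph{bundle}. When the ears are added one at a time, the new sites form segments, each joining two distinct sites already present. By (1.2) there are therefore at most $C(k)d^{k/2}$ bundles of size $k$. They fall into finitely many orbits under the signed permutations of the coordinates that $\gamma$ does not use. The size of each orbit is a rational polynomial in $d$, of degree at most $k/2$.

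For a bundle $S$, let $f(S)$ be the probability, over the labels, that $\gamma$ has no rival inside $\gamma\cup S$. This number is rational, being the volume of a rational polytope, and $f(\emptyset)=1$. If $U$ is the largest vacant bundle, then $W(\gamma)=\IE[f(U)1_{\{\gamma\subseteq\cV\}}]$. Define $\hat f$ recursively by $f(S)=\sum_{S'\subseteq S}\hat f(S')$, the sum being over bundles. Then $|\hat f(S)|\le C(|S|)$.

Fix $k$. The difference between $f(U)$ and $\sum_{S\subseteq U,\,|S|\le k}\hat f(S)$ vanishes if $|U|\le k$. Otherwise, each bundle in $U$ of size at most $k$ is contained in a vacant bundle with size in $(k,k+r]$. So the difference is at most $C(k)$ times the number of the latter bundles. By (0.1) and Lemma 1.2,
\[
\Big|W(\gamma)-\sum_{|S|\le k}\hat f(S)\,e^{-u\capa(\gamma\cup S)}\Big|\le C(k)\,s^{\#\gamma}d^{-k/2}.
\]
By Lemma 1.2 again, each exponential equals $(zs)^{\#\gamma+|S|}$ times the sum of $1$ and an expandable function. Grouping the bundles by orbits, we obtain the first claim.

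If $\gamma$ is generic, its rivals are obtained by permuting the steps of a subpath, so that their number is bounded. Those with only one site off $\gamma$ exchange two consecutive steps. There are $n-1$ such sites, and each has a smaller label than the site it replaces with probability $\frac12$. Since $\capa(\gamma)=n+1-(3n+1)s+O(s^2)$, we get (2.7).
\end{proof}

We call a path \emph{admissible} if all its subpaths with at most $m$ steps are tame. For an admissible path $\gamma$ with $n$ steps we put $M(\gamma)=W(\gamma)$ if $n\le m$, and otherwise
\[
M(\gamma)=M(\gamma[0,n-1])\,\frac{W(\gamma[n-m,n])}{W(\gamma[n-m,n-1])}\,. \tag{2.8}
\]
For other paths $M=0$. The weight $M$ is invariant under reversal and under lattice isometries. By Lemma 2.3 each site contributes a factor comparable to $s$. Hence, if an admissible path $\gamma$ is cut between two consecutive sites into $\gamma^1$ and $\gamma^2$,
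\[
cM(\gamma^1)M(\gamma^2)\le M(\gamma)\le CM(\gamma^1)M(\gamma^2). \tag{2.9}
\]

\begin{proposition}
If $\gamma$ is tame and $\#\gamma\le T$, then $\frac12M(\gamma)\le W(\gamma)\le2M(\gamma)$.
\end{proposition}

\begin{proof}
Fix $j>m$. It suffices to show that the values of
\[
\log W(\gamma[i,j])-\log W(\gamma[i,j-1]),\quad\text{for $i=0$ and $i=j-m$,} \tag{2.10}
\]
differ by at most $T^{-2}$. Let $\cP$ consist of the pairs of sites of $\gamma$ that are at least $2\tau$ steps apart. By (2.4) we may work under $\IP_\cP$, at the cost of an error $4T^{-4}$. Under this law, the probability that $x_j$ is vacant given that $\gamma[i,j-1]$ is vacant is the same for both values of $i$.

Let $l\in\{j-1,j\}$, and condition on $\gamma[i,l]\subseteq\cV$. For $k\ge1$, let $A_k$ be the union of the events $R_{x_t}$, relative to the path $\gamma[i,l]$, over $t\in[i,l]\cap(j-4\tau k,\,j-4\tau(k-1)]$. The sequence $(A_k)$ is one-dependent, and by (2.3) each $A_k$ has probability at most $\delta=C/d$. Let $Z_k$ be the probability that no $A_{k'}$ with $k'\ge k$ occurs, and let $q_k=Z_k/Z_{k+1}$. The conditional probability of $E(\gamma[i,l])$ is $q_1Z_2$. The factor $Z_2$ does not depend on $l$, because the trajectories that it involves avoid $x_j$. So we only need to compare, for fixed $l$, the values of $q_1$ for the two choices of $i$.

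Let $a_{k,t}\le\delta^{t/2}$ be the probability of $A_k\cap\dots\cap A_{k+t-1}$. Writing $1_{A_{k'}^c}=1-1_{A_{k'}}$ successively for $k'=k,k+1,\dots$, and using one-dependence, we obtain the classical identity
\[
Z_k=Z_{k+1}+\sum_{t\ge1}(-1)^ta_{k,t}Z_{k+t+1},\quad\text{that is,}\quad
q_k=1+\sum_{t\ge1}\frac{(-1)^ta_{k,t}}{q_{k+1}\cdots q_{k+t}}\,.
\]
As $q_k=1$ for large $k$, backward induction gives $q_k\ge\frac12$ for all $k$.

Let $n=16a$. By the choice of $m$, the joint law of $A_1,\dots,A_n$ is the same for both values of $i$. The absolute difference $e_k$ between the two values of $q_k$ therefore satisfies, for $k\le n$,
\[
e_k\le\sum_{t\ge1}2^{t+1}\delta^{t/2}(e_{k+1}+\dots+e_{k+t})+2\sum_{t>n+1-k}(2\sqrt\delta)^t .
\]
The bound $e_k\le\delta^{(n+1-k)/4}$ is trivial for $k>n$, and it follows for all $k$ by backward induction. Thus $e_1\le\delta^{4a}\le T^{-3}$, which completes the proof.
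\end{proof}

We can now define the growth rate. Call the isometry class of a tame path with $m-1$ steps a \emph{type}. The set of types is finite and does not depend on $d\ge m$. If $\alpha$ is such a path and $x$ is a neighbor of its last site, we write $\alpha x$ for the extended path, and $\alpha^x$ for the path formed by the last $m-1$ steps of $\alpha x$. We define a matrix $\mathsf A$, acting on functions of the type, by
\[
\mathsf A\phi(\alpha)=\sum_{x:\ \alpha x\text{ tame}}\frac{W(\alpha x)}{W(\alpha)}\,\phi(\alpha^x). \tag{2.11}
\]

\begin{proposition}
The matrix $\mathsf A$ has a real eigenvalue $\mu=\mu(d,u)$ with an eigenvector $\phi=1+O(\lambda s)$, such that $\log(\mu/z)$ is expandable and
\[
\mu=z\Big(1+3us-2s-\frac{zs}2+O(\lambda^2s^2)\Big). \tag{2.12}
\]
\end{proposition}

\begin{proof}
If $\alpha$ uses $k$ coordinates, the $2(d-k)$ steps in a new coordinate give isometric tame extensions, and there are at most $2m$ other steps. By Lemma 2.3 the entries of $\mathsf A/z-\mathsf A_0$ are thus expandable, where $\mathsf A_0\phi(\alpha)=\phi(\alpha^x)$ for a step in a new coordinate. After $m-1$ such steps every type becomes generic. Hence $1$ is a simple eigenvalue of $\mathsf A_0$, and all other eigenvalues vanish. Its right eigenvector is constant, and its left eigenvector is the point mass at the generic type.

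Near $\mathsf A_0$ this eigenvalue and its normalized eigenvector are real analytic functions of the entries. The Taylor coefficients of the eigenvalue are rational, by the implicit function theorem applied to the characteristic polynomial. This proves the first claim. It also shows that, up to $O(\lambda^2s^2)$, $\mu$ equals the row sum of $\mathsf A$ at the generic type.

A generic path has exactly $2d-2$ tame extensions, since only the opposites of its last two steps are forbidden. Each contributes $zs(1+O(\lambda s))$. All but a bounded number are generic, and by (2.7) these contribute $zs(1+3us-zs/2+O(\lambda^2s^2))$. This gives (2.12).
\end{proof}

It will be convenient to view $M$ as the law of a random path. Under $Q_y$, the path $(Y_n)$ starts at $y$, and each of its first $m-1$ steps is uniform among the steps that keep it tame. Later, when its last $m-1$ steps form the path $\alpha$, it moves to $x$ with probability $W(\alpha x)\phi(\alpha^x)/(\mu W(\alpha)\phi(\alpha))$, provided that $\alpha x$ is tame. For any path $\gamma$ from $y$ with $n$ steps we then have
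\[
cs\mu^n\,Q_y[Y[0,n]=\gamma]\le M(\gamma)\le Cs\mu^n\,Q_y[Y[0,n]=\gamma]. \tag{2.13}
\]
Every step has conditional probability at most $2s$. Applying (1.2) to the last $J$ steps, we see that
\[
Q_y[Y_j=x\mid Y_0,\dots,Y_i]\le C(J)\,d^{-J/2},\quad\text{whenever }j-i\ge J. \tag{2.14}
\]
With $J=\tau$ this gives
\[
Q_y\big[\,|Y_j-Y_i|\le\rho\text{ for some }i,j\le T\text{ with }j-i\ge\tau\big]\le CT^2d^{\rho-\tau/2}\le d^{-3\rho}. \tag{2.15}
\]
Outside the event in (2.15), the path $Y[0,T]$ is tame.

\section{Absence of percolation for $\mu\le1-\varepsilon$}

We first show that a vacant crossing of polynomial length has probability at most $d^{-d^2}$. This is so small that we can then pass to infinite volume without changing $u$. Let $L=3d^2T$, and let $G_x$ be the event that a vacant path in $B(x,L)$ joins $x$ to a site at distance $L$ from $x$.

\begin{proposition}
If $\mu\le1-\varepsilon$, then $\IP[G_0]\le d^{-d^2}$.
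\end{proposition}

\begin{proof}
Call a tame path with at most $T$ sites a \emph{piece} if it has exactly $T$ sites, or if it ends within distance $\rho$ of a site that it visited at least $\tau$ steps earlier. By Proposition 2.4, (2.13) and (2.15), the sum of $W(\beta)$ over the pieces $\beta$ with a given starting point is at most
\[
C(\mu^{T}+d^{-3\rho})\le Cd^{-3\rho}. \tag{3.1}
\]

On $G_0$, consider a cheapest vacant path $\gamma$ from $0$ to some site at distance $L$. Let $\beta_1$ be its longest tame initial segment with at most $T$ sites. Since $\gamma$ is induced, the next site can only destroy tameness by violating (2.2), so $\beta_1$ is a piece. We then restart just after the last site of $\gamma$ at distance less than $\rho$ from $\beta_1$, define $\beta_2$ in the same way, and continue. Each round advances the starting point by at most $T+\rho$, so we obtain $d^2$ pieces in this way. They form a family $\Gamma$, and $E(\Gamma)$ occurs.

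By Lemma 2.2 i), $W(\Gamma)\le\prod_i2W(\beta_i)$. Given $\beta_i$, the starting point of $\beta_{i+1}$ lies within distance $\rho$ of it, which leaves at most $CTd^\rho$ choices. With (3.1) we conclude that $\IP[G_0]\le(CTd^{-2\rho})^{d^2}$.
\end{proof}

\begin{theorem}
If $\mu\le1-\varepsilon$, then $\eta(u)=0$.
\end{theorem}

\begin{proof}
Let $L_k=4^kL^{20}$. A $0$-tree rooted at $x$ is the set $\{x\}$. A $(k+1)$-tree rooted at $x$ is the union of a $k$-tree rooted at $x$ and a $k$-tree rooted at some $y$ with $|y-x|=3L_k$. A $k$-tree lies within distance $L_k$ of its root, so these two halves are at distance at least $L_k$. The number $N_k$ of $k$-trees rooted at $0$ satisfies $N_{k+1}\le(7L_k)^dN_k^2$, whence
\[
N_k\le(28L_0)^{d\,2^k}\le d^{\,Cd\,2^k}. \tag{3.2}
\]
An infinite component contains sites at every distance from each of its sites. If it contains $0$, then for every $k$ it contains a $k$-tree $\mathcal T$ rooted at $0$, and $G_x$ occurs for all $x\in\mathcal T$.

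Fix a $k$-tree $\mathcal T$, and let $\IP'$ be the law obtained by deleting the trajectories that meet two of the balls $B(x,L)$, $x\in\mathcal T$. The events $G_x$ are independent under $\IP'$. Seen from $x\in\mathcal T$, the other points of $\mathcal T$ form groups of $2^j$ points at distance at least $L_j$, for $0\le j<k$. By (1.3), $g(y)\le|y|^{-d/5}$ when $|y|\ge d^2$. So by (1.1), the expected number of deleted trajectories that meet $B(x,L)$ is at most
\[
2u\,(3L)^{2d}\sum_{j\ge0}2^j(L_j/2)^{-d/5}\le\log2 .
\]
It follows that $\IP'[G_x]\le2\,\IP[G_x]$. Since deletion enlarges the vacant set,
\[
\IP\Big[\bigcap_{x\in\mathcal T}G_x\Big]\le\prod_{x\in\mathcal T}\IP'[G_x]\le\big(2d^{-d^2}\big)^{2^k}.
\]
We sum over $\mathcal T$, use (3.2), and let $k$ tend to infinity.
\end{proof}

\section{Percolation for $\mu\ge1+\varepsilon$}

In this section we apply the second moment method to concatenations of independent blocks stacked in the direction of increasing height. We then combine the two bounds on $u_*$. Up to Theorem 4.5 we assume that $\mu\ge1+\varepsilon$.

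Given integers $n$ and $H$, a \emph{block} is a tame path $(x_0,\dots,x_{n-1})$ such that $h(x_{n-1})-h(x_0)=H$ and, for all $i$,
\[
h(x_i)-h(x_0)\ge i\wedge\rho,\qquad h(x_{n-1})-h(x_i)\ge(n-1-i)\wedge\rho. \tag{4.1}
\]
We let $Z$ be the sum of $M(\beta)$ over the blocks $\beta$ that start at $0$.

\begin{lemma}
One can choose $n\in[d^{K+1},T]$ and $H$ so that $Z\ge T^{-4}\mu^n$.
\end{lemma}

\begin{proof}
Run $Y$ from $0$ for $T_1=T/d$ steps. Call a step isolated if its coordinate is not used in the $m$ steps before it, nor in the $m$ steps after it. The expected number of other steps is at most $CT_1/d$. Changing the sign of an isolated step preserves the isometry class of each subpath with at most $m$ steps, and hence the probability of the path. So, given everything else, the signs of the isolated steps are independent and fair. As $T_1=d^{2K+3}$, it follows that $|h(Y_{T_1})|\ge d^{K+1}$ with probability at least $\frac12$.

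Call a path a bridge if it starts at its minimal height and ends at its maximal height. Let $Z_l$ be the total weight of the bridges from $0$ with $l$ steps. On the event above, some subpath with at least $d^{K+1}$ steps is a bridge or a reversed bridge. Cutting it out, and using (2.9) and (2.13), we find
\[
s\mu^{T_1}\le CT_1\sum_{d^{K+1}\le l\le T_1}\mu^{T_1-l}Z_l .
\]
Hence $Z_l\ge T^{-2}\mu^l$ for some $l$ in this range.

We extend each of these bridges at both ends by $\rho$ upward steps, each in a coordinate not used in the neighboring $m$ steps. This preserves admissibility. Each added step can be chosen in at least $d/2$ ways, and multiplies the weight by at least $cs$. So with $n=l+2\rho+1$, the paths from $0$ that satisfy (4.1) have total weight at least $cT^{-2}\mu^n$. By (2.15), those which are not tame have weight at most $Cd^{-3\rho}\mu^n$. It remains to pick the best among at most $T$ values of $H$.
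\end{proof}

We fix such $n$ and $H$. A \emph{chain} is a concatenation $\gamma$ of $N$ blocks $\gamma_1,\dots,\gamma_N$, where $\gamma_1$ starts at $0$, and each further block starts one step $e_1$ after the end of the preceding one. Distinct blocks occupy disjoint ranges of heights, and these ranges are the same for all chains. By (4.1), chains are tame. The union of two chains is thin.

We let $\mathbf P$, with expectation $\mathbf E$, be the law on chains under which the shapes of the blocks are independent with law $M(\cdot)/Z$. The successive starting points then form a random walk $S_j$, $j\ge0$.

\begin{lemma}
One has
\[
\sum_{j\ge1}\sup_x\sqrt{2\,\mathbf P[S_j=x]}\le d^{-5\rho},\qquad
\sum_{j\ge0}\sup_x\mathbf E\big[(1+|S_j-x|)^{-4}\big]\le Cd^2. \tag{4.2}
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be the displacement of a block. By (2.13), (2.14) and Lemma 4.1, its point probabilities are at most $C(J)T^4d^{-J/2}$, for any fixed $J$. The same then holds for $S_j$, $j\ge1$.

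In particular, with probability at least $\frac12$ the coordinates of $\zeta$ are not all equal. Since they are exchangeable, $\mathbf P[\zeta_1\ne\zeta_2]\ge1/d$. For fixed $l$, let $\pi(x)=(x_{2i-1}-x_{2i})_{1\le i\le l}$. Given their absolute values, the non-zero coordinates of $\pi(\zeta)$ have independent fair signs. Let $N_i$ count the blocks, among the first $j$, for which the $i$-th coordinate is non-zero. It is binomial with success probability at least $1/d$. The Littlewood--Offord inequality \cite{Er}, applied to each coordinate, and H\"older's inequality give
\[
\sup_v\mathbf P[\pi(S_j)=v]\le C(l)\,\mathbf E\Big[\prod_{i\le l}(1+N_i)^{-1/2}\Big]\le C(l)\,(d/j)^{l/2}.
\]
The geometric mean of our two bounds, with $l=16$ and $J$ large, yields the first claim. With $l=5$ we see that for any $t\ge1$ the expectation in (4.2) is at most $t^{-4}+Ct\,(d/j)^{5/2}$. Taking $t=\sqrt{j/d}$ when $j\ge d$ gives the second claim.
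\end{proof}

We now fix a chain $\gamma$. All the estimates below are uniform in $\gamma$ and $N$. Let $\cN_k$ be the set of sites at distance less than $\rho$ from $\gamma$ whose height lies in the range of the $k$-th block, so that $|\cN_k|\le CTd^\rho$.

Let $\beta$ be a block in this range of heights. We call it \emph{close} if it meets $\cN_k$. It splits into maximal subpaths contained in $\gamma$, which we call \emph{stretches}, and maximal subpaths disjoint from $\gamma$, which we call \emph{arcs}. As $\gamma$ is induced, a stretch is a subpath of $\gamma_k$ or of its reversal. Let $v(\beta)$ be the number of sites of $\beta$ in $\cN_k\setminus\gamma$, and note that $\beta$ has at most $1+v(\beta)$ stretches. If $\beta$ is close, and each arc lying between two stretches has at least $r$ sites, we set
\[
\Psi_k(\beta)=C_1^{1+v(\beta)}\prod_{\sigma\text{ stretch of }\beta}M(\sigma)^{-1}, \tag{4.3}
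\]
and otherwise $\Psi_k(\beta)=0$. Finally let $\Delta_k(\beta)=\sum_{x\in\gamma,\,y\in\beta}\ka(x-y)$, which is at most $T^{-4}$.

\begin{lemma}
If $C_1$ is large enough, then for every chain $\gamma'$,
\[
\frac{\IP[E(\gamma)\cap E(\gamma')]}{W(\gamma)W(\gamma')}\le\prod_{k=1}^Ne^{3\Delta_k(\gamma'_k)}\prod_{k:\ \gamma'_k\text{ close}}\Psi_k(\gamma'_k). \tag{4.4}
\]
\end{lemma}

\begin{proof}
Suppose first that an arc between two stretches has fewer than $r$ sites. Then some subpath of $\gamma'$ is an ear of $\gamma$. Almost surely, either this ear is cheaper than the part of $\gamma$ between its endpoints, or the reverse holds. So one of the two chains contains a rival of the other, and the left-hand side vanishes.

Otherwise, remove from $\gamma'$ all sites within $2\tau$ steps of a site at distance less than $\rho$ from $\gamma$. What remains is a family $\Gamma'$, and $\{\gamma\}\cup\Gamma'$ is a family as well. Let $S$ be the set of removed sites that are not on $\gamma$. Each of them is within $2\tau$ steps of a site counted by some $v(\gamma'_k)$, so that $|S|\le C\sum_kv(\gamma'_k)$. By Lemma 2.2 ii) and i),
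\[
\IP[E(\gamma)\cap E(\gamma')]\le(Cs)^{|S|}\,W(\gamma)W(\Gamma')\prod_ke^{3\Delta_k(\gamma'_k)}. \tag{4.5}
\]

For each stretch $\sigma$ of each block, let $\sigma^\circ$ be the possibly empty path obtained by removing its first $2\tau$ sites. These paths and $\Gamma'$ form a family of subpaths of $\gamma'$. We apply Lemma 2.2 iii) to this family, and then split off the paths $\sigma^\circ$ one by one with Lemma 2.2 i). By Lemma 2.2 ii) and Proposition 2.4, $s^{\#\sigma-\#\sigma^\circ}W(\sigma^\circ)\ge cM(\sigma)$. Therefore
\[
W(\gamma')\ge(cs)^{|S|}\,W(\Gamma')\prod_\sigma cM(\sigma). \tag{4.6}
\]
The claim follows on dividing (4.5) by (4.6).
\end{proof}

Let $F_k(y,y')$ be the sum of $2\Psi_k(\beta)M(\beta)/Z$ over the blocks $\beta$ from $y$ to $y'-e_1$ in the $k$-th range of heights. The next lemma is where the assumption on $\mu$ and the lower bound on the length of arcs are used.

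\begin{lemma}
One has $\sum_{y,y'}F_k(y,y')\le d^{2\rho}$ and $\sup_{y,y'}F_k(y,y')\le d^{-2\rho-1}$.
\end{lemma}

\begin{proof}
We cut a block into its stretches and arcs. By (2.9) the weights of the stretches cancel against (4.3). With Lemma 4.1, and for a suitable $C_2$, the contribution of $\beta$ is thus at most
\[
CT^4\mu^{-|\beta\cap\gamma|}\prod_{\alpha\text{ arc of }\beta}U(\alpha),\qquad\text{where }U(\alpha)=\mu^{-\#\alpha}\,C_2^{V(\alpha)}M(\alpha), \tag{4.7}
\]
and $V(\alpha)$ is the number of visits of $\alpha$ to $\cN_k$.

By (2.14), given its past up to any time $i$, the path $Y$ visits $\cN_k$ during $[i+\tau,T]$ with probability at most $CT^2d^{\rho-\tau/2}\le1/d$. As in Lemma 1.3 iii), the expectation of $C_2^{V(Y[0,T])}$ is therefore bounded. By (2.13), for each $l\le T$,
\[
\sum_{\alpha\text{ from }x,\ \#\alpha=l}U(\alpha)\le Cs,\qquad\text{and}\qquad
\sum_{\alpha\text{ from $x$ to $x'$},\ \#\alpha=l}U(\alpha)\le C(J)\,s\,d^{-J/2}\ \text{ if }l>J. \tag{4.8}
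\]
The second bound follows from the first by splitting off the last $J$ steps and using (1.2). By reversal, the first bound also holds when the last site is prescribed.

Consider the blocks with $t\ge1$ stretches. Each stretch can be chosen in at most $T^2$ ways, and the length of each arc in at most $T$ ways. The first and last arcs, if present, have one end adjacent to a given site. So each contributes a factor at most $C$. Each of the other $t-1$ arcs has at least $r$ sites, and both its ends are adjacent to given sites. So it contributes at most $Cd^{1-(r-1)/2}$. As $\mu\ge1$ and $r=6a+6$, the total over all these blocks, with arbitrary endpoints, is at most
\[
CT^8\big(CT^3d^{(3-r)/2}\big)^{t-1}\le CT^8d^{1-t}. \tag{4.9}
\]
A close block without stretches can be cut at a visit to $\cN_k$, and such blocks contribute at most $CT^6d^\rho$ in total. This proves the first claim.

Now fix $y,y'$ and a large integer $J$. By (4.9), the blocks with more than $J$ stretches contribute at most $CT^8d^{-J}$. Consider next the blocks with at most $J$ stretches and an arc with more than $J$ sites. Since $y$ and $y'$ are fixed, the second bound in (4.8) applies to that arc even if it is the first or the last one. These blocks thus contribute at most $C(J)T^{11}d^{1-J/2}$. In the remaining blocks $|\beta\cap\gamma|\ge n/2$. By (4.7) and (4.9) they contribute at most $CT^8\mu^{-n/2}\le CT^8e^{-d/4}$. The second claim follows for $J$ large enough.
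\end{proof}

\begin{theorem}
If $\mu\ge1+\varepsilon$, then $\eta(u)>0$.
\end{theorem}

\begin{proof}
We first show that the $\mathbf P$-expectation over $\gamma'$ of the right-hand side of (4.4) is at most $Cd^{4\rho}$. We write $\Delta_k$ and $\Psi_k$ for the values at $\gamma'_k$.

Let $D_k$ be the distance between the starting points of $\gamma_k$ and $\gamma'_k$. If $x\in\gamma_l$ and $y\in\gamma'_k$ are distinct, then $|x-y|\ge|l-k|$, and hence $1+D_k\le5T|x-y|$. It follows that
\[
\Delta_k\le d^{-b}\Big(\frac{5T}{1+D_k}\Big)^4\sum_{x\in\gamma,\,y\in\gamma'_k,\,x\ne y}|x-y|^{-2}\le\frac{CT^6d^{-b}}{(1+D_k)^4}\,.
\]
By (4.2), given any starting point of the $k$-th block, the expectation of $\sum_{j\ge k}(e^{6\Delta_j}-1)$ is at most $CT^6d^{2-b}\le\frac12$. Expanding the product and using the Markov property, as in Khas'minskii's lemma, we obtain under the same conditioning
\[
\mathbf E\Big[\prod_{j\ge k}e^{6\Delta_j}\Big]\le2. \tag{4.10}
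\]

As $e^{3\Delta_k}\le2$, the expectation that we wish to bound is at most
\[
\sum_{I\subseteq\{1,\dots,N\}}\mathbf E\Big[\prod_{k\in I}2\Psi_k\prod_{k\notin I}e^{3\Delta_k}\Big]. \tag{4.11}
\]
We split $I$ into maximal intervals, called runs, which are separated by gaps.

For a run of $l$ blocks, we sum the product of the $l$ kernels $F_k$ over all $l+1$ variables. We bound the factors in an even position, except a final one, by their supremum. By Lemma 4.4 the result is at most $d^{4\rho-\lfloor(l-1)/2\rfloor}$. The sum of this bound over $l$ is at most $4d^{4\rho}$.

A gap of $j$ blocks, with both endpoints prescribed, has weight at most $\sup_x\sqrt{2\,\mathbf P[S_j=x]}$, by (4.10) and the Cauchy--Schwarz inequality. By (4.2) the sum over $j\ge1$ is at most $d^{-5\rho}$. In particular the part before the first run, which may be empty, contributes at most $2$. By (4.10) so does the part after the last run. Hence (4.11) is at most
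\[
2+4\sum_{t\ge1}(4d^{4\rho})^t\,d^{-5\rho(t-1)}\le Cd^{4\rho}.
\]

Now let $X_N=\sum_\gamma\mathbf P[\gamma]\,1_{E(\gamma)}/W(\gamma)$, where the sum runs over the chains with $N$ blocks. Then $\IE[X_N]=1$, and by Lemma 4.3 and the above, $\IE[X_N^2]\le Cd^{4\rho}$. Thus $\IP[X_N>0]\ge cd^{-4\rho}$, uniformly in $N$. On this event a self-avoiding vacant path with $nN$ sites starts at $0$. Letting $N$ tend to infinity, we get $\eta(u)>0$.
\end{proof}

We can now prove the main result.

\begin{theorem}
There are polynomials $P_k$, $k\ge1$, with rational coefficients and of degree at most $k$, such that {\rm(0.4)} holds for every $N$.
\end{theorem}

\begin{proof}
Write $u=\lambda+v$. By Proposition 2.5 there is a rational polynomial $\Pi$, with $\Pi(0,0,\cdot)=0$, such that uniformly in $|v|\le1$,
\[
\log\mu=-v+\Pi(s,\lambda s+vs,e^{-v})+o(\varepsilon). \tag{4.12}
\]
By the implicit function theorem, the equation $v=\Pi(s,t+vs,e^{-v})$ has a solution $v_0(s,t)$ that is analytic near $(0,0)$, vanishes there, and has rational Taylor coefficients. The derivative in $v$ of the second term on the right of (4.12) is $O(\lambda s)$. So at $v=v_0(s,\lambda s)\pm2\varepsilon$ we have $\log\mu=\mp(2+o(1))\varepsilon$. Theorems 3.2 and 4.5 now show that
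\[
|u_*-\lambda-v_0(s,\lambda s)|\le2d^{-K}. \tag{4.13}
\]

The terms of degree $k$ in the Taylor series of $v_0$, evaluated at $(s,\lambda s)$, add up to $P_k(\lambda)s^k$, with $P_k$ a rational polynomial of degree at most $k$. The functions $\lambda^js^k$ have distinct orders of magnitude, so (4.13) shows that $P_k$ does not depend on $K>k$. Taking $K=N+2$ we obtain the expansion. Finally (2.12) gives $v_0(s,\lambda s)=3\lambda s-\frac52s+O(\lambda^2s^2)$.
\end{proof}

\begin{remark}\rm
1) The two terms of $P_1$ have different origins. The term $3\lambda$ is due to dependence: the capacity of a typical path is $1-3s+O(s^2)$ per site. The constant $-\frac52$ is due to the geometry of the lattice, and is the same as in the expansion $s+\frac52s^2+O(s^3)$ of the critical density of Bernoulli site percolation, cf.~\cite{HM}. The proof reduces the determination of each further $P_k$ to a finite computation.

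\medskip
2) We do not know how fast the coefficients of $P_k$ grow, or whether the series is Borel summable. Our estimates lose a power of $d$ at several places, and so give no information on the critical exponents in a fixed dimension. It would also be interesting to obtain a similar expansion for the level sets of the Gaussian free field. \hfill$\square$
\end{remark}

\end{document}
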